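# Momentum Distribution for Hard-Sphere Bosons in a Trap beyond the First Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Wigner distribution of hard-sphere bosons of diameter $a$ in a wide trap is derived rigorously from the exact grand canonical state, at temperatures comparable with that of condensation. At thermal momenta it is determined through order $a^{3/2}$. In the region with condensate the phonon distribution at momenta of order $a^{1/2}$ is proved, together with the $a^{1/2}$ corrections to the total and condensate densities.

&nbsp;

Chou, Yang and Yu [1] calculated the coordinate-momentum distribution of trapped bosons to first order in the scattering length $a$. They assumed the local density approximation, perturbation theory [2] in the gaseous phase, and the phonon Hamiltonian of Lee and Yang [3] in the region with condensate. We shall remove all three assumptions for hard spheres and carry the expansion one order further.

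We take the kinetic energy to be $-\Delta$ and the temperature to be 1, and put $g=8\pi a$, $\epsilon=\sqrt g$, $\rho_0=(4\pi)^{-3/2}\zeta(3/2)$. Let $V$ be the trap potential and $\mu$ the chemical potential, and fix $M\ge1$. We assume that $U=V-\mu$ is locally Lipschitz, grows at infinity at least like a positive power of $|x|$, and obeys

$$U\ge-Ma,\qquad |\nabla U|\le a^4\ \text{ wherever } U\le 2M. \tag{1}$$

This covers $V=V_0(x/L)$, with $V_0\ge0$ and $\mu\le Ma$, for all $L\ge Ca^{-4}$. It thus includes the thermodynamic limit at fixed $a$. The central density may be any fixed multiple of $\rho_0$.

A *cell* $Q$ is a cube of side $a^{-2}$ at whose center $U=-\mu_Q\le M$. With $\gamma_1$ the exact one-particle density matrix, define

$$\gamma_Q(r)=\frac1{|Q|}\int_Q\gamma_1\Big(x+\frac r2;x-\frac r2\Big)dx,\qquad \rho=\gamma_Q(0),\qquad \nu=\frac{\mu_Q}{g}-2\rho_0 . \tag{2}$$

The Fourier transform $W(p)=\int e^{-ip\cdot r}\gamma_Q(r)dr$ is the Wigner distribution averaged over the cell. Let $G_s$ be the kernel of $(e^{-\Delta+s}-1)^{-1}$. We write $\Lambda=\ln(1/a)$, and $\tilde O(x)$ for $O(x\Lambda^C)$.

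**Theorem.** *The following hold as $a\to0$, uniformly in the trap and the cell.*

*(A) For every smooth $f$ with compact support not containing $p=0$,*

$$\int f(p)\Big[W(p)-\frac1{e^{p^2-\mu_Q+2g\rho}-1}\Big]dp=\tilde O(a^2). \tag{3}$$

*(B) If $\nu\le-1/M$, then for $|r|\le M/\sqrt a$,*

$$\gamma_Q(r)=G_{-g\nu}(r)+o(\sqrt a). \tag{4}$$

*(C) If $\nu\ge1/M$, then for $|r|\le M/\sqrt a$,*

$$\gamma_Q(r)=\rho_s+\int e^{ip\cdot r}n(p)\frac{dp}{(2\pi)^3}+o(\sqrt a), \tag{5}$$

$$n(p)=\frac{p^2+g\nu}{2e_p}\coth\frac{e_p}2-\frac12,\qquad e_p=\sqrt{p^4+2g\nu p^2},\qquad \rho_s=\nu+\frac32\sqrt{\frac{a\nu}\pi}. \tag{6}$$

*In particular*

$$\rho=\rho_0+\nu+\sqrt{a\nu/\pi}+o(\sqrt a). \tag{7}$$

*(D) If $|\nu|\le1/M$, then $\rho=\rho_0+\nu_++O(a^{1/4})$, where $\nu_+=\max(\nu,0)$.*

The coefficients agree with the formal theory of the uniform gas [3,4]. What is new is their proof. For traps, rigorous results have given the leading order, in the Gross–Pitaevskii and mean-field limits [5,6]. Bogoliubov corrections to the density matrix have been proved in scaling limits on a fixed torus [7], and announced for the thermodynamic limit at zero temperature [8]. In the thermodynamic limit at our temperatures, the free energy is known to first order [9]. Its next term, whose derivative corresponds to (7), is known as an upper bound for integrable potentials [10]. The first-order density is known as a lower bound at fugacity below 1 [11]. We know of no earlier proof of (3), (5) or (7).

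The proof begins with equations for the density matrices. These also admit superflow and vortices, and so give only an upper bound on $\rho$. A matching lower bound comes from inserting a long path into the gas, and the two bounds together force (5).

Constants $C,c$ may depend on $M$ and on the number of fields involved. *Negligible* means smaller than every power of $a$. It suffices to treat sequences $a\to0$ along which $\nu$ converges or tends to $-\infty$.

## 1. The Collision Expansion

Let $h_t$ be the kernel of $e^{t\Delta}$, and put $h=h_1$, $P=e^\Delta$, $P^U=e^{\Delta-U}$. Let $\gamma_k$ be the expectation of $k$ creation and $k$ annihilation operators in normal order, and $\Gamma_k=\max(1,\sup\gamma_1,\dots,\sup\gamma_k)$.

In the Feynman–Kac representation [12], a *leg* is a Brownian path of duration 1 with generator $\Delta$ and weight $\exp(-\int U)$. Two legs *collide* if at some time they are within distance $a$. Consider collision-free sets of legs in which one leg leaves each $x_i$, one leg ends at each $y_j$, and each of any number of integrated internal points emits and receives one leg. Their total weight, divided by the partition function, is $\gamma_k(x_1,\dots;y_1,\dots)\ge0$.

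We use commuting symbols $\psi,\bar\psi$ and write $\langle\psi(x_1)\cdots\psi(x_k)\bar\psi(y_1)\cdots\bar\psi(y_k)\rangle=\gamma_k$. Monomials with unequal numbers of $\psi$ and $\bar\psi$ have expectation zero. Put $\partial=\delta/\delta\bar\psi$, $\bar\partial=\delta/\delta\psi$, $D=\psi+\partial$ and $\bar D=\bar\psi+\bar\partial$.

A leg ends either at an internal point or at some $y_j$. Removing a leg that ends at $u$ therefore inserts $D(u)$. Likewise, removing a leg whose starting point $x'$ is not prescribed inserts $\bar D(x')$. Apply inclusion–exclusion to the collisions of the leg leaving $x$. For a monomial $\psi(x)F$ with $k$ pairs of fields this gives

$$\langle\psi(x)F\rangle=\langle(P^UD)(x)F\rangle-\int K^U\langle D(u)D(u')\bar D(x')F\rangle\,dx'du\,du'+\mathcal R. \tag{8}$$

Here $K^U(x,x';u,u')$ is the weight of two colliding legs $x\to u$ and $x'\to u'$. The sum of the last two terms is nonpositive, and $\mathcal R\ge0$. Moreover $\mathcal R$ is bounded by the analogous expression with three legs joined by two collisions.

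*Two legs.* Let $K$ be $K^U$ for $U=0$, and put $r=|x-x'|$, $s=|u-u'|$. The relative motion first reaches the core at a time with density $8\pi a(1-a/r)h_{2t}(r-a)$. The point it reaches has distance between $s-a$ and $s+a$ from $u-u'$. Laplace transformation shows that

$$8\pi\int_0^1h_{2t}(r)h_{2-2t}(s)\,dt=(r^{-1}+s^{-1})\,h_2(r+s).$$

This gives explicit upper and lower bounds for $K$ when $r,s\ge2a$. Otherwise we bound the collision probability by 1. With $d$ the diameter of the four points, we obtain

$$K\le Ca(r^{-1}+s^{-1})e^{-cd^2},\qquad |K-gK_0|\le Ca^2(r^{-1}+s^{-1})^2e^{-cd^2}, \tag{9}$$

$$K_0=\int_0^1dt\int dz\;h_t(x-z)h_t(x'-z)h_{1-t}(z-u)h_{1-t}(z-u').$$

For $d\le C\Lambda$ the same comparison holds for the collision probability given the end points, with error $\tilde O(a^2)(r^{-1}+s^{-1})^2$. The kernel $K_0$ is symmetric in $u,u'$, and for any kernel $A$,

$$\int K_0\,A(u'-x')\,dx'du'=h(x-u)\,(PA)(0). \tag{10}$$

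Let $S$ be 1 plus the sum of the inverse distances among the $x_i$ and among the $y_j$. By (8) and (9),

$$0\le\langle(P^UD)(x)F\rangle-\langle\psi(x)F\rangle\le CaS\,\Gamma_{k+1}. \tag{11}$$

*Three legs.* Call a leg $\eta$ *regular* if $|\eta(t)-\eta(t')|\le\Lambda(|t-t'|+a^2)^{1/2}$ for all $t,t'$. Irregular legs have negligible weight, with Gaussian decay in the end points.

Freeze a regular leg $\eta'$. A collision with a regular bridge from $x$ to $u$ at time $t\le1/2$ requires $|x-\eta'(0)|\le C\Lambda(t+a^2)^{1/2}$. It also brings the legs within $C\Lambda a$ at the next time of the form $la^2$, which has probability at most $C\Lambda^3l^{-3/2}$. Summing over the permitted $l$, and treating $t\ge1/2$ alike, bounds the collision probability by

$$\tilde O(a)\,[\varphi(x-\eta'(0))+\varphi(u-\eta'(1))],\qquad \varphi(x)=\frac{\mathbf 1(|x|\le C\Lambda)}{|x|+a}. \tag{12}$$

In $\mathcal R$, freeze the leg common to both collisions and use (12) twice. The singularities are at worst inverse squares. Hence, if every field in $F$ is smeared with $P$,

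$$0\le\mathcal R\le\tilde O(a^2)\,\Gamma_{k+2}. \tag{13}$$

## 2. Bounds on the Density Matrices

We show that, although $\mu$ may be positive,

$$\Gamma_k\le C_k\quad\text{for every }k. \tag{14}$$

Let $n=\ell^2\le1/a$ be an integer. Iterate the left inequality of (11) $n$ times in each variable. Since $P^U\le e^{Ma}P$ pointwise and $\sum_{j\ge1}h_j\le\rho_0$,

$$\Gamma_k\le C\sup\,(P^n)^{\otimes2k}\gamma_k+C\Gamma_{k-1}. \tag{15}$$

*A rough bound.* Take $\ell\approx a^{-1/4}$ and a ball $B$ of radius $\ell$. Let $\Sigma$ be the Gibbs state with potential $U-\sqrt a\,\mathbf 1_B$, and $\mathcal F$ its free energy functional. Let $n^*$ be the supremum of the mean particle number in $\Sigma$ over balls of radius $\ell$. It is finite because of the hard core.

Choose a ball with mean number at least $n^*/2$. Take $j_1^2+j_2^2=1$ with gradients $O(1/\ell)$, where $j_1=1$ on that ball and $j_1=0$ outside its double. The localized states $\Sigma_1,\Sigma_2$ [13] obey the hard-core condition. The IMS formula and subadditivity of entropy give

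$$\mathcal F(\Sigma_1)+\mathcal F(\Sigma_2)\le\mathcal F(\Sigma)+C\ell^{-2}n^*.$$

Since $\Sigma$ minimizes $\mathcal F$, it follows that $\mathcal F(\Sigma_1)\le C\sqrt a\,n^*$.

Half the kinetic energy of $\Sigma_1$, minus its entropy, is at least $-C\ell^3$ by comparison with the ideal gas. For the other half we use Dyson's inequality [14]: for $r_1>a$, the kinetic energy of hard spheres is at least $3ar_1^{-3}$ times the number of particles with a neighbor within $r_1$. At most $C\ell^3r_1^{-3}$ particles have no such neighbor. Choosing $ar_1^{-3}$ to be a large multiple of $\sqrt a$ gives $n^*\le C\ell^3/\sqrt a$.

In the original state, the Golden–Thompson inequality and convexity now give $\ln\langle e^{\sqrt aN_B}\rangle\le\sqrt a\,n^*\le C\ell^3$. Thus $\langle N_B^k\rangle\le C(\ell^3/\sqrt a)^k$. In (15) bound $\gamma_k$ by the mean of its two diagonal values and apply Hölder's inequality. By induction,

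$$\Gamma_k\le C_k\,a^{-k/2}. \tag{16}$$

*The uniform bound.* For a kernel $A$, let $\mathcal C_A=\iint A(x-y)\bar\partial_x\partial_y$ be the operator that contracts one pair of fields. We write 1 for the identity kernel. Then $\mathbb H[F]=\langle e^{\mathcal C_1}F\rangle$ is the antinormally ordered expectation. On smeared fields it is integration against a probability measure, the Husimi measure.

Let $\ell\le a^{-1/3}$ be a power of $1/a$, and put $\phi=P^n\psi$ and $f_k(x)=\mathbb H|\phi(x)|^{2k}$. By (15) and Hölder's inequality, $\Gamma_k\le C\sup f_k+C\Gamma_{k-1}$. In particular $\Gamma_1^2\le C\Gamma_2$.

Each contraction of $\phi$ with $\bar\phi$ is $O(\ell^{-3})$. With $F=\phi(x)^{k-1}\bar\phi(x)^k$, convexity of $|z|^{2k}$ therefore gives

$$(P-1)f_k(x)\ge2k\langle((P-1)\phi)(x)F\rangle-C\ell^{-3}\Gamma_{k-1}. \tag{17}$$

Using (11) in (17), with $k+1$ in place of $k$, we find

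$$(P-1)f_{k+1}\ge-Ca\Gamma_{k+1}-C\ell^{-3}\Gamma_k. \tag{18}$$

Where $U(x)\le3a$ we can do better. By (1), $|U|\le Ca$ within distance $a^{-2}$ of $x$. Use (8) in (17). All parts of the collision term have the same sign, so we may keep only $\langle\psi(u)\psi(u')\bar\psi(x')F\rangle$, with the four vertex points at mutual distances of order 1 and within $2\ell$ of $x$. There $K^U\ge ca$.

Iterating the right inequality of (11), smear these three fields with $P^{2n}$, at a cost $Ca\ell^2\Gamma_{k+2}$. Since $h_{2n}(u-\cdot)\ge c\,h_n(x-\cdot)$ and $\gamma_{k+1}\ge0$, the smeared expectation is at least $cf_{k+1}(x)-C\Gamma_k$. With (13),

$$(P-1)f_k\ge ca f_{k+1}-C\ell^{-3}\Gamma_k-Ca^2\ell^2\Gamma_{k+2}. \tag{19}$$

Where $U(x)\ge3a$, we have $U\ge2a$ within distance $a^{-2}$. Iterating the left inequality of (11) $a^{-2}$ times then gives $f_{k+1}(x)\le C\Gamma_k$, the remainder being negligible by (16).

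Now consider $f=f_{k+1}+Af_k$ with $A$ a large constant. Either $\sup f\le C\Gamma_k$, or $f$ has a maximum in the compact set $\{U\le3a\}$. At the maximum $(P-1)f\le0$. Add (18) to $A$ times (19), and absorb the term $\Gamma_{k+1}/A$. In both cases, for $k\ge1$,

$$\Gamma_{k+1}\le C(\beta_1\Gamma_k+\beta_2\Gamma_{k+2}),\qquad \beta_1=(a\ell^3)^{-1},\quad \beta_2=a\ell^2. \tag{20}$$

If $\beta_1\beta_2\to0$, induction on $j$ gives $\Gamma_{k+1}\le C_{k,j}(\beta_1\Gamma_k+\beta_2^{\,j}\Gamma_{k+1+j})$.

Take $\ell\approx a^{-0.24}$, so that $\beta_1\approx a^{-0.28}$ and $\beta_2\approx a^{0.52}$. By (16) the last term is less than 1 for large $j$. Together with $\Gamma_1^2\le C\Gamma_2$, this gives $\Gamma_k\le C_ka^{-0.28k}$. Repeating the argument with $\ell\approx a^{-1/3}$ proves (14).

## 3. The Equations for a Cell

Within distance $O(a^{-2})$ of $Q$ we have $U=-\mu_Q+O(a^2)$. The kernels below decay exponentially on the scale $a^{-1/2}$, so by (14) more distant points are negligible.

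Choose $m$ with $ca\le m^2\le C$ and $|\mu_Q+m^2|\le Ca$. Put $P_m=e^{-m^2}P$ and $G=G_{m^2}=\sum_{j\ge1}P_m^j$. Then $G\le Ce^{-cm|x|}/(1+|x|)$ and $|\nabla G|\le C(1+|x|)^{-2}$.

Define the Wick-ordered expectation [15] by $w[F]=\langle e^{-\mathcal C_G}F\rangle$. Its kernels $w_k$ are bounded. Conjugation by $e^{\mathcal C_G}$ turns $D$ into $\mathcal D=\psi+(1+G)\partial$, and $P_m(1+G)=G$. Hence (11) says that $(1-P_m)w_k=O(aS)$ in each variable.

Put $\mathbb P=P_m^{\otimes2k}$ and $\tilde w_k=\mathbb Pw_k=\sum_{j\ge1}\mathbb P^j(1-\mathbb P)w_k$. Differentiating the Gaussians gives

$$|w_k-\tilde w_k|\le CaS,\qquad|\nabla\tilde w_k|\le C\sqrt a,\qquad|\nabla^2\tilde w_k|\le Ca\Lambda. \tag{21}$$

Let $F$ be a product of fields smeared with $P_m$. In (8) replace $K^U$ by $ge^{-2m^2}K_0$, and evaluate by (10) the two contractions inside the vertex. The result is

$$\begin{aligned}w[((1-P_m)\psi)(x)F]={}&(\mu_Q+m^2-2gG(0))\,w[(P_m\mathcal D)(x)F]\\&-ge^{-2m^2}\int K_0\,w[{:}\mathcal D(u)\mathcal D(u')\bar{\mathcal D}(x'){:}\,F]+\tilde O(a^2).\end{aligned} \tag{22}$$

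The colons mean that the derivatives act only on $F$.

For the rest of this section let $\nu$ be bounded and $m=\epsilon\kappa$, with $c\le\kappa\le C$. Let $Y_s$ be the kernel of $(-\Delta+s)^{-1}$, and $Y=Y_{\kappa^2}$. Comparing the sum defining $G$ with an integral gives

$$G(0)=\rho_0-\frac{\epsilon\kappa}{4\pi}+O(a),\quad|G(x)-\epsilon Y(\epsilon x)|\le\frac C{|x|(1+|x|)},\quad\|G-\epsilon Y(\epsilon\,\cdot)\|_1\le C\Lambda. \tag{23}$$

We pass to the variable $\xi=\epsilon x$. From now on a *polynomial* is a finite sum of monomials in $\psi(\xi_i)$ and $\bar\psi(\xi_j)$, integrated against measures with uniformly bounded total variation and exponential tails. To define $\omega[F]$, replace $\psi(\xi)$ by $(P_m\psi)(x+\xi/\epsilon)$, apply $w$, and average over $x\in Q$. The functional $\omega$ is bounded. A translation by $|\xi|\le a^{-1/2}$ changes it by $O(a)$. For $|r|\le M/\sqrt a$,

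$$\gamma_Q(r)=G(r)+\omega[\psi(\epsilon r)\bar\psi(0)]+O(a). \tag{24}$$

Introduce

$$J=(\kappa^2+\nu-|\psi|^2)\psi,\qquad\Phi=Y*J,\qquad E=\psi-\Phi=Y*(-\Delta+|\psi|^2-\nu)\psi .$$

Let $\{A,B\}$ be the sum of all single contractions between $A$ and $B$ with kernel $Y$. We claim that

$$\omega[E(\xi)F]=\epsilon\int Y(\xi-\xi')\,\omega\Big[\frac\kappa{2\pi}\psi(\xi')F+\{J(\xi'),F\}\Big]d\xi'+\tilde O(\epsilon^2). \tag{25}$$

To see this, move all vertex points in (22) to $x$, using (21). In the terms with no contraction, the first-order Taylor term vanishes by reflection symmetry about $x$, leaving an error $\tilde O(a^2)$. In the terms with one contraction to a point $y$ of $F$, the error is at most $Ca[a+(1+|x-y|)^{-2}]$. Terms with several contractions obey the same bound, summed over $y$. Convolution with $(1-P_m)^{-1}=1+G$ turns all these errors into $\tilde O(a)$. Replacing $G$ by means of (23) also costs $\tilde O(a)$, and gives (25).

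Call a polynomial *spread* if the one-point marginals of its measures have densities bounded in $L^{4/3}$. For such $F$,

$$\omega[|F|^2]+\epsilon\,\omega[\{\bar F,F\}]\ge-C\epsilon^{3/2}. \tag{26}$$

Indeed, $\mathbb H\big[|e^{-\mathcal C_{1+G}}F|^2\big]\ge0$. In terms of $w$, this is $|F|^2$ plus all contractions between $\bar F$ and $F$, with kernel $P_mG$. Both $(P_mG)^2$ and $|P_mG-\epsilon Y(\epsilon\,\cdot)|$ are at most $C|x|^{-3/2}=C\epsilon^{3/2}|\xi|^{-3/2}$. The Hardy–Littlewood–Sobolev inequality gives (26).

Write $A\simeq B$ if $A-B$ is an integral of polynomial multiples of $E$ and $\bar E$. By (25), $\omega[A]-\omega[B]=O(\epsilon)$ in that case. Substituting $\Phi$ for $\psi$ turns any $F$ into an equivalent spread polynomial. Therefore

$$\omega[|F|^2]\ge-C\epsilon\quad\text{for every polynomial }F. \tag{27}$$

Finally, $\nabla\Phi=\nabla Y*J$ and $\Delta\Phi=\kappa^2\Phi-J$ are polynomials. With $\sigma=|\psi|^2-\nu_+$,

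$$\tfrac12\Delta|\Phi|^2\simeq|\nabla\Phi|^2+(|\psi|^2-\nu)|\psi|^2=|\nabla\Phi|^2+\sigma^2+|\nu|\sigma. \tag{28}$$

This is the identity behind the maximum principle for the Ginzburg–Landau equation. For $|\nu|\ge1/M$ it exhibits $-\sigma$ as a sum of squares:

$$\sigma\simeq\sigma_2:=-2Y_{2|\nu|}*(|\nabla\Phi|^2+\sigma^2). \tag{29}$$

## 4. The Gaseous Phase

First let $-C\le\nu\le-1/M$, and choose $\kappa^2=-\nu$. Then $G=G_{-g\nu}$, $\sigma=|\psi|^2$, and $\Phi$ is purely cubic.

Multiplying (29) by $|F|^2$ and using (27) gives $\omega[|\psi F|^2]\le C\epsilon$. Applying (27) to $A\pm B$, for nonconstant monomials $A$ and $B$, shows that $\omega$ is $O(\epsilon)$ on every nonconstant monomial.

The right side of (25) contains no constant term, so it is in fact $\tilde O(\epsilon^2)$. If $F$ has no constant term and $\Phi$ is substituted for $\psi$, the bracket in (26) has none either. For such $F$, (27) therefore improves to $-C\epsilon^{3/2}$. Repeating the argument gives $\omega[\psi(\xi)\bar\psi(0)]=O(\epsilon^{3/2})$, and (24) yields (4).

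Next let $\nu\to-\infty$, and choose $m^2=-\mu_Q\gg a$. Iteration of the left inequality of (11) bounds $\gamma_k$ by $\sum_\pi\prod_iG_{m^2/2}(x_i-y_{\pi i})$, up to a negligible term. Inserting this in the collision term of (8) gives, again up to a negligible term,

$$|(1-P_m)w_1(x;y)|\le Ca\,\frac{e^{-cm|x-y|}}{1+|x-y|}.$$

Convolution with $1+G$ gives $w_1=O(a/m)=o(\sqrt a)$. Also $G-G_{-g\nu}=O(a/m)$. This completes the proof of (B).

## 5. Insertion of a Long Path

Let $\nu$ be bounded and $\kappa=1$. The matrix $\gamma_1(x;y)$ is a sum over open paths from $x$ to $y$. Each path must avoid itself and a gas of closed loops drawn from the Gibbs measure [12].

Keep only the paths of $N\approx a^{-7/4}$ legs. Their *skeleton* $x_0,\dots,x_N$ is a Gaussian walk independent of the gas, and we take $x_0$ uniform in $Q$. Given the gas and the skeleton, the legs are independent bridges.

Let $q_j$ be the sum, over the legs of the gas, of the probabilities that they collide with leg $j$. Let $q_{ij}$ be the probability that legs $i$ and $j$ collide, and $s_j=q_j+\sum_{i\ne j}q_{ij}$. Let $\mathcal G$ be the event that:

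- the skeleton stays within $1/a$ of $x_0$, with steps at most $\Lambda/2$;
- the legs of the gas that come near $Q$ are regular;
- all $s_j\le1/20$.

The first two conditions fail with negligible probability, and we assume them in all expectations below.

We use the Lovász local lemma [16]. Suppose that events $A$ depend on independent variables, and that numbers $t_A<1$ satisfy $\Pr(A)\le t_A\prod_B(1-t_B)$, where $B$ runs over the other events sharing a variable with $A$. Then no event occurs with probability at least $\prod_A(1-t_A)$.

Our events are that leg $j$ hits the gas or is irregular, and that legs $i,j$ collide. On $\mathcal G$, up to negligible terms, we may take $t_A=q_j(1+8s_j)$ and $t_A=q_{ij}(1+8s_i+8s_j)$ respectively. The path thus survives with probability at least a constant times $e^{-\mathcal Y}$, where

$$\mathcal Y=\sum_jq_j+\sum_{i<j}q_{ij}+C\sum_js_j^2 .$$

Its weight is $e^{N\mu_Q+O(Na^2)}$. By (14), the integral of $\gamma_1$ over $|y-x|\le1/a$ is at most $Ca^{-3}$. Hence

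$$N\mu_Q\le-\ln\mathbb E[\mathbf 1_{\mathcal G}e^{-\mathcal Y}]+O(Na^2+\Lambda). \tag{30}$$

The particles have bounded correlation functions by (14), and so do the skeleton points, because $\sum_lh_l\le\rho_0$. Thus (12) gives $\mathbb Es_j^2=\tilde O(a^2)$ and $\mathbb Es_j^3=\tilde O(a^3)$. In particular $\mathcal G$ fails with probability $\tilde O(a^{5/4})$.

Removing a leg of the gas as in (8), and using (9)–(11), we find

$$\mathbb Eq_j=g\rho+\tilde O(a^2),\qquad\mathbb Eq_{j,j+l}=g\,h_l(0)\,(1+\tilde O(a)). \tag{31}$$

For the first formula, use (10) with $A=1+\gamma_Q$; by (11), $(PA)(0)=\rho+O(a)$. Jensen's inequality in (30), conditioned on $\mathcal G$, now gives

$$\rho\ge\rho_0+\nu-\tilde O(a^{3/4}). \tag{32}$$

This proves (D). Indeed, put $t=\omega[|\psi|^2]=\rho-\rho_0+O(\epsilon)$. Averaging (28) over translations and using (27) gives $t(t-\nu)\le C\epsilon$. By (27) and (32), $t\ge\nu_+-C\epsilon$. So $t=\nu_++O(\sqrt\epsilon)$.

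*Tilting the path.* To reach order $\sqrt a$, the path must be allowed to prefer regions of low density. Fix $\tau\ge1$ and $0<\delta<1/2$. Take $N$ to be a multiple of $n=\lceil\tau/g\rceil$, and divide the path into blocks $b$ of $n$ legs.

Let $\theta_b$ be a function of the gas and the skeleton of block $b$. Suppose that $|\theta_b|\le\delta$, and that $\theta_b$ has mean zero given the gas and the two ends of the block. Then $\prod_b(1+\theta_b)$ is a probability density.

Let $z_i$ be the positions of the particles of the gas, and put $X_b=g\sum_{j\in b}\sum_ih(x_j-z_i)$. We claim that

$$\tau(\nu+\rho_0-\rho)\le\max_b\Big\{\mathbb E\big[\theta_bX_b+(\tfrac12+\delta)\theta_b^2\big]+\tilde O(\sqrt a)\|\theta_b\|_2\Big\}+C\epsilon\sqrt\tau+o(\epsilon), \tag{33}$$

where $C$ is independent of $\tau$.

Apply Jensen's inequality in (30) to the tilted law conditioned on $\mathcal G$. The entropy of each block is at most $(\frac12+\delta)\mathbb E\theta_b^2$. The tilt changes the moments of $s_j$ by a bounded factor, since each term involves at most four blocks. The conditioning costs $\tilde O(Na^{9/4})$, because $\mathcal Y\ge0$ has mean $O(Na)$ and the logarithm of the density is $O(Na)$. By (31), pairs of legs in different blocks contribute at most $Ca\sqrt n\le C\epsilon\sqrt\tau$ per block.

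It remains to show that, within one block, $\sum q_{ij}$ and $\sum q_j-X_b$ have standard deviations $\tilde O(\sqrt a)$. Then (33) follows from (31) and the Cauchy–Schwarz inequality.

For $\sum q_{ij}$, halve the block repeatedly [17]. There are $O(\Lambda)$ generations, and within one generation the sums between the two halves of different intervals are independent. Consider two increments of the walk with $l_1$ steps in common and $l_2$ steps belonging to only one of them. Their covariance determinant, per coordinate, is at least a constant times $l_1l_2$. By (12), the corresponding product of two $q_{ij}$ has mean $\tilde O(a^2)(1+l_1)^{-3/2}(1+l_2)^{-3/2}$. Summation shows that two halves of length $l$ give second moment $\tilde O(a^2l)$. Each generation therefore has variance $\tilde O(a^2n)=\tilde O(a)$.

For the other sum put $R_j=q_j-g\sum_ih(x_j-z_i)$. We show that

$$|\mathbb E[R_iR_j\mid\text{skeleton}]|\le\tilde O(a^2)\,[a+(1+|x_i-x_j|)^{-2}].$$

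For $|x_i-x_j|\le C\Lambda$ this follows from (12). Otherwise two different legs $x'\to u'$ and $x''\to u''$ of the gas are involved. Removing them gives, with error $\tilde O(a^3)$,

$$\int k_i(x',u')\,k_j(x'',u'')\,\langle D(u')D(u'')\bar\psi(x')\bar\psi(x'')\rangle,$$

$$k_j(x',u')=\frac{gK_0(x_j,x';x_{j+1},u')}{h(x_j-x_{j+1})}-g\,h(x_j-x')h(x'-u').$$

By (10), $k_j$ annihilates every function of $u'-x'$. Expand the expectation in $w$ and $1+G$.

- Contractions within one leg vanish.
- In the term without contractions, the Taylor terms of orders 0 and 1 vanish. By (21) the rest is $\tilde O(a^3)$.
- In a term with one contraction between the legs, the constant Taylor term vanishes. The rest is $\tilde O(a^2)(|x_i-x_j|^{-2}+\sqrt a\,|x_i-x_j|^{-1})$.
- Two contractions give $\tilde O(a^2)|x_i-x_j|^{-2}$.

This proves the bound. Since $\mathbb E(1+|x_i-x_j|)^{-2}\le C/(1+|i-j|)$, summing over the block gives $\tilde O(a)$. This establishes (33).

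## 6. The Region with Condensate

Let $\nu\ge1/M$ and $\kappa=1$. Write $F^\circ$ for the value of $F$ at the constant field $\psi=\sqrt\nu$. Every polynomial below has a definite charge, that is, a fixed number of $\psi$ minus $\bar\psi$. Expectations are taken only of polynomials of charge zero.

*The leading order.* By (24) and (32), $\omega[\sigma]\ge-C\epsilon$. Then (29) and (27) show that $\omega[\sigma^2]$ and $\omega[|\nabla\Phi|^2]$ are $O(\epsilon)$. The difference

$$|\xi|^2\int_0^1|\nabla\Phi(t\xi)|^2dt-|\Phi(\xi)-\Phi(0)|^2$$

is an integral of squares. So $\omega[|\psi(\xi)-\psi(0)|^2]\le C\epsilon(1+|\xi|^2)$.

A monomial of charge zero differs from its value at $\sqrt\nu$ by multiples of $\sigma$, of $\psi(\xi)-\psi(0)$, and of its conjugate. The Cauchy–Schwarz inequality that follows from (27) therefore gives

$$\omega[F]=F^\circ+O(\sqrt\epsilon). \tag{34}$$

*Comparison with phonons.* Let $\partial_1,\partial_2$ be the derivatives with respect to the real and imaginary parts of $\psi$. Define

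$$\omega_B[F]=F^\circ+\epsilon\Big(b_0\int\partial_1F+\frac12\sum_{j=1,2}\iint C_j\,\partial_j\partial_jF\Big)^{\!\circ}, \tag{35}$$

$$C_1=\tfrac12(Y_{2\nu}-Y),\qquad C_2=\tfrac12(Y_0-Y),\qquad 2b_0\sqrt\nu=\frac{3\sqrt{2\nu}}{8\pi}.$$

The kernels $C_j$ are bounded, with $C_1(0)=(1-\sqrt{2\nu})/8\pi$ and $C_2(0)=1/8\pi$.

The functional $\omega_B$ satisfies (25), with $\omega$ on the right side replaced by evaluation at $\sqrt\nu$. Indeed $E^\circ=0$ and $\{A,B\}=\frac12\sum_j\iint Y\,\partial_jA\,\partial_jB$. The terms in which $F$ is differentiated agree because

$$(-\Delta+2\nu)C_1=\tfrac12(1-2\nu)Y,\qquad-\Delta C_2=\tfrac12Y.$$

The remaining terms agree because $2\nu b_0+\sqrt\nu\,(3C_1(0)+C_2(0))=\sqrt\nu/2\pi$.

Put $\mathsf d=(\omega-\omega_B)/\epsilon$. By (25) and (34), $A\simeq B$ implies $\mathsf d[A]-\mathsf d[B]\to0$. By (23) and (24),

$$\rho=\rho_0+\nu+\epsilon\frac{\sqrt{2\nu}}{4\pi}+\epsilon\,\mathsf d[\sigma]+O(a). \tag{36}$$

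The main property of $\mathsf d$ is

$$\mathsf d[|F|^2]\ge-o(1)\quad\text{whenever }F^\circ=0. \tag{37}$$

For spread $F$, (26), (34) and (35) give

$$\mathsf d[|F|^2]\ge-\tfrac12\big(\partial_1F,Y_{2\nu}\partial_1F\big)^\circ-\tfrac12\big(\partial_2F,Y_0\partial_2F\big)^\circ-o(1).$$

For general $F$, fix $s>0$ and substitute $\Psi_s=Y_s*((s-\sigma_2)\psi)$ for $\psi$. By (29), $\Psi_s\simeq\psi$. It is spread and equals $\sqrt\nu$ at the constant field. Its linearization there is $sY_s$, because $\sigma_2$ vanishes to second order. The two quadratic forms are then at most $Cs^2(Y_s*Y_0*Y_s)(0)=C'\sqrt s$. Letting $a\to0$ and then $s\to0$ proves (37), uniformly for polynomials with common bounds on their measures.

Combining (37) with (29), we obtain

$$\mathsf d[\sigma]=-\nu^{-1}\,\mathsf d[|\nabla\Phi|^2+\sigma^2]+o(1)\le o(1),\qquad\mathsf d[|\psi F|^2]\le\nu\,\mathsf d[|F|^2]+o(1). \tag{38}$$

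By (36), this is the upper bound in (7). By (32), $\mathsf d[\sigma]$ and $\mathsf d[\sigma^2]$ are bounded.

*The lower bound.* We now choose the tilt in (33). All estimates are uniform in the block, whose index we omit.

Resample the skeleton of the block independently, with the same two ends, and let $X'$ be the new value of $X$. Put $Z=X-X'$ if both skeletons stay within $\tau/\epsilon$ of their start, and $Z=0$ otherwise. Then $Z=\sum_i\alpha(z_i)$, with $\int\alpha=0$ and $\int|\alpha|\le3\tau$. With the origin at the start of the block, define the polynomial $\mathcal Z=\int\alpha(z)\sigma(\epsilon z)dz$.

The moment $\mathbb EZ^k$ is the integral of $\prod\alpha(z_i)$ against the diagonal of $\gamma_k$, plus terms with repeated particles. The latter are $O(\mathbb E\int\alpha^2)=O(a)$. Expand $\gamma_k$ in $w$ and $G$.

- A contraction at a single point vanishes, since $\int\alpha=0$.
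- Two or more contractions give at most $C\,\mathbb E\iint|\alpha\alpha|G^2=\tilde O(a)$.
- One contraction has weight $\mathbb E\iint|\alpha\alpha|G=O(\epsilon)$, so its coefficient may be evaluated by (34).

Adding $\omega_B[\mathcal Z^k]$ to the last contribution, we get for $k\ge2$

$$\epsilon^{-1}\mathbb EZ^k=\mathbb E\,\mathsf d[\mathcal Z^k]+v\,\mathbf 1_{k=2}+o(1),\qquad v=2\nu\,\mathbb E\iint\alpha(z)\alpha(z')Y_{2\nu}(\epsilon(z-z')). \tag{39}$$

As $a\to0$, the rescaled $\alpha$ becomes the difference of the occupation measures of two Brownian paths of duration $\tau$ with common ends. Each of the two diagonal terms of the double integral has mean

$$2\int_0^\tau(\tau-t)(e^{t\Delta}Y_{2\nu})(0)\,dt=\frac{2\tau}{4\pi\sqrt{2\nu}}+O(\sqrt\tau).$$

The cross terms are at most $C\iint(t+t'-2tt'/\tau)^{-3/2}dt\,dt'=O(\sqrt\tau)$. The truncation has probability $O(e^{-c\tau})$, and changes $v$ by $O(1)$ by Hölder's inequality. Thus $v=\tau\sqrt{2\nu}/\pi+O(\sqrt\tau)$.

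We must show that this variance comes from small values of $Z$. Consider the measures $\epsilon^{-1}z^2\Pr(Z\in dz)$. By (37), (38) and the Cauchy–Schwarz inequality, $\mathsf d[\mathcal Z^{2k+2}]\le(3\tau\nu)^2\,\mathsf d[\mathcal Z^{2k}]+o(1)$ for $k\ge1$. By (39), the moments are therefore bounded, and any limit measure $\lambda$ has compact support.

For every real polynomial $p$, (37) and (39) give $\int p^2d\lambda\ge v\,p(0)^2$. The Weierstrass theorem then gives $\lambda(\{0\})\ge v$. If $\chi(Z)$ denotes $Z$ clipped to $[-\delta,\delta]$, it follows that

$$\mathbb E\chi(Z)^2\ge\epsilon\,(v-o(1)). \tag{40}$$

Take $\theta=-\mathbb E'\chi(Z)$, where $\mathbb E'$ averages over the resampled skeleton. Exchanging the two skeletons reverses the sign of $Z$. Hence $\theta$ has conditional mean zero, and

$$\mathbb E[\theta X]=-\tfrac12\mathbb E[Z\chi(Z)]\le-\tfrac12\mathbb E\chi(Z)^2,\qquad\mathbb E\theta^2\le\tfrac12\mathbb E\chi(Z)^2=O(\epsilon).$$

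The second inequality follows from $\mathbb E\theta^2=-\frac12\mathbb E[(\theta-\theta')\chi(Z)]$, where the resampled copy $\theta'$ is uncorrelated with $\theta$. Now (33) and (40) give

$$\rho\ge\rho_0+\nu+\epsilon\Big[(1-2\delta)\frac{\sqrt{2\nu}}{4\pi}-\frac C{\sqrt\tau}-o(1)\Big].$$

Let $a\to0$, and then $\tau\to\infty$ and $\delta\to0$. With (36) and (38), this shows that $\mathsf d[\sigma]\to0$, which is (7).

*The distribution.* By (37) and (38), $\mathsf d[|\nabla\Phi|^2]\to0$ as well. The integral of squares used before (34) then gives $\mathsf d[|\psi(\xi)-\psi(0)|^2]\to0$, uniformly for bounded $\xi$. Since $\gamma_1$ is real and

$$2\,\mathrm{Re}\,\psi(\xi)\bar\psi(0)=2\nu+\sigma(\xi)+\sigma(0)-|\psi(\xi)-\psi(0)|^2,$$

we may replace $\omega$ by $\omega_B$ in (24), with error $o(\epsilon)$.

Comparison of sums with integrals gives $G(r)+\epsilon(Y_s-Y)(\epsilon r)=G_{gs}(r)+O(a)$ for bounded $s\ge0$. Also $\nu+2\epsilon b_0\sqrt\nu=\rho_s$. Therefore

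$$\gamma_Q(r)=\rho_s+\tfrac12\,[G_0(r)+G_{2g\nu}(r)]+o(\sqrt a). \tag{41}$$

To compare this with (6), use the sums over integers $l$

$$n(p)+\frac12=\sum_l\frac{p^2+g\nu}{(2\pi l)^2+e_p^2},\qquad\frac1{e^t-1}+\frac12=\sum_l\frac t{(2\pi l)^2+t^2}.$$

Average the second sum over $t=p^2$ and $t=p^2+2g\nu$. The terms $l=0$ of the two expressions coincide. The others differ in total by $O(a^2)(1+p^2)^{-2}$, which is integrable. This proves (C).

## 7. Wigner Double Distribution

It remains to prove (A). Take $m^2=\max(-\mu_Q,a)$ and $F=(P_m\bar\psi)(y)$ in (22). Average over $x\in Q$ at fixed $x-y$, and put $w_Q=\gamma_Q-G$.

By (10), the terms of the vertex with one contraction equal $2g\,(P_mw_Q)(0)\,(P_mG)(x-y)$, up to $O(a^2)$. Moreover $(P_mw_Q)(0)=\rho-G(0)+O(a)$.

Test the equation in $x-y$ against a function whose Fourier transform is $f/[\hat P_m(1-\hat P_m)]$, where $\hat P_m=e^{-p^2-m^2}$. Since $f$ vanishes near $p=0$, this function is $1-P_m$ applied to a Schwartz function. Because $(1-P_m)w_k=O(aS)$, each term on the right side of (22) with no contraction contributes $O(a^2)$. Thus, when integrated against $f$,

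$$W=\hat G+(\mu_Q+m^2-2g\rho)\,\hat G(1+\hat G)+\tilde O(a^2),\qquad\hat G=\frac1{e^{p^2+m^2}-1}. \tag{42}$$

The coefficient $\mu_Q+m^2-2g\rho$ is $O(a)$, so (42) is equivalent to (3). The theorem is proved.

In the gaseous phase, (42) with $m^2=-\mu_Q$ is Eq. (15) of Ref. [1], now with a controlled error. In the region with condensate, (3) and (7) show that the thermal particles have the Bose distribution with energy

$$p^2+g\nu+2g\sqrt{a\nu/\pi}+o(a^{3/2}).$$

The first two terms are Eq. (23) of Ref. [1], and the third is the next order. The function $n(p)$ in (6) is their Eq. (22), with $k_0^2=g\nu$. Its contribution to (5) is of order $\sqrt a$ at distances of order $a^{-1/2}$, so (5) determines $W$ on the phonon scale, to any fixed fraction of $k_0$. The noncondensed density, taken to be $\rho_0$ in Ref. [1], is $\rho_0-\frac12\sqrt{a\nu/\pi}+o(\sqrt a)$.

The theorem has three limitations. The quantity $\rho_s$ is the density of particles with momenta $o(\sqrt a)$, and we do not prove phase coherence across the whole trap. In the shell $|\nu|<1/M$ at the edge of the condensate we have only (A) and (D), so the critical region is not resolved. Finally, no attempt has been made to optimize the trap width in (1).
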